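\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\vertex{\operatorname{vert}}
\def\cn{\operatorname{\mathfrak{cn}}}
\def\E{\operatorname{\textsf{E}}}
\def\aff{\operatorname{aff}}
\def\lin{\operatorname{lin}}
\def\conv{\operatorname{conv}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Optimal edge lengths]{Optimal edge length bounds\\ for convex normality and normality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rational $d$-polytope whose edges have lattice lengths $\ge d$ is $k$-convex-normal for all $k$, and that a lattice $d$-polytope whose edges have lattice lengths $\ge d-1$ is integrally closed. The first bound is optimal for every $k>2$ and the second for every $d\ge3$. They replace the bounds $kd(d+1)$ of Gubeladze and $2d(d+1)$ of Haase and Hofmann. The same method answers Oda's question in the positive, in all dimensions, for smooth polytopes without triangular $2$-faces.
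\end{abstract}

\maketitle

\section{Polytopes with long edges}\label{intro}

By a polytope we always mean a convex one. A polytope $P\subset\RR^d$ is called \emph{lattice}, resp.\ \emph{rational}, when its vertex set $\vertex(P)$ lies in $\ZZ^d$, resp.\ in $\QQ^d$. An edge $[v,v+lu]$, where $u\in\ZZ^d$ is primitive and $l>0$, has \emph{lattice length} $l$. We write $\E(P)$ for the smallest lattice length of an edge of a rational polytope $P$ and, following \cite{HH}, put
$$
G(P)=\bigcup_{v\in\vertex(P)}P\cap(v+\ZZ^d).
$$
For a lattice polytope this is just $P\cap\ZZ^d$.

\begin{definition}
(a) A lattice polytope $P$ is \emph{integrally closed} if, for every $c\in\NN$, each lattice point of $cP$ is a sum of $c$ lattice points of $P$.

(b) (\cite{Gub}) Let $k\ge2$ be rational. A rational polytope $P$ is \emph{$k$-convex-normal} if
$$
cP=G\big((c-1)P\big)+P\qquad\text{for all rational } c\in[2,k].
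$$
\end{definition}

Integrally closed polytopes are in particular \emph{normal}, i.~e., they satisfy (a) with respect to the affine lattice generated by their own lattice points.

The starting point of the subject is the following fact (\cite{EW,LTZ}, \cite[Prop.~1.3.3]{BGT}): for a lattice polytope $R$ of dimension $\le d$ and $m\in\NN$,
\begin{equation}\label{multiples}
m\ge d-1\quad\Longrightarrow\quad mR\ \text{is integrally closed}.
\end{equation}
Its proof triangulates $R$, so it depends on the edge lengths of $mR$ having a large common divisor. At the 2007 Oberwolfach workshop it was conjectured that, for simple polytopes, it is enough for the edges to be long in terms of the dimension \cite[p.~2310]{mfo}.

Gubeladze \cite{Gub} proved this for all polytopes, introducing convex normality for the purpose. He showed that $P$ is $k$-convex-normal if $\E(P)\ge kd(d+1)$, and that a lattice polytope is integrally closed if $\E(P)\ge4d(d+1)$, or if it is a simplex with $\E(P)\ge d(d+1)$. Haase and Hofmann \cite{HH} observed that $2$-convex-normal lattice polytopes are already integrally closed. This gives $2d(d+1)$, to our knowledge the best general bound until now. They also extended convex normality to pairs, proving $P+Q=G(P)+Q$ when the normal fan of $Q$ refines that of $P$ and the edges of $Q$ are at least $d$ times as long as their counterparts in $P$.

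Our first result removes the dependence on $k$ and gives the exact dependence on $d$.

\begin{theorem}\label{main}
Let $P\subset\RR^d$ be a rational $d$-polytope with $\E(P)\ge d$.

{\rm(a)} $P+Q=G(P)+Q$ for every rational polytope $Q$ with the same normal fan as $P$ and with $\E(Q)\ge d$.

{\rm(b)} $P$ is $k$-convex-normal for every $k\ge2$.

\noindent For no $d\ge1$ and $k>2$ does {\rm(b)} hold with a smaller bound in place of $d$.
\end{theorem}

For lattice polytopes one more unit can be saved. The outcome is that the common divisor in (\ref{multiples}) can be dispensed with at no cost.

\begin{theorem}\label{lattice}
Every lattice $d$-polytope $P$ with $\E(P)\ge d-1$ is integrally closed. For no $d\ge3$ can the bound be lowered to $d-2$.
\end{theorem}

Equivalently, an ample line bundle on a $d$-dimensional projective toric variety, however singular, defines a projectively normal embedding as soon as its degree on every invariant curve is $\ge d-1$.

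Both theorems come from a local argument, which sometimes applies to polytopes with short edges as well. Recall that a lattice $d$-polytope in $\RR^d$ is \emph{smooth} if at each vertex the primitive edge vectors form a basis of $\ZZ^d$. \emph{Oda's question} asks whether all such polytopes are integrally closed. The answer is known to be positive, for instance, in dimension $3$ (see \cite{CL}), for polytopes with at most $d+3$ facets \cite{Robins}, and for combinatorial products of simplices, in particular cubes (see \cite{Curtis,CLL}; the latter traces the result to Ikeda). We add the following class.

\begin{theorem}\label{smooth}
Let $P$ be a smooth polytope. Assume that, for every $r\ge2$, the faces of $P$ which are $r$-simplices have edges of lattice lengths $\ge r$. Then $P$ is integrally closed. In particular, all smooth polytopes without triangular $2$-faces are integrally closed.
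\end{theorem}

Here is the plan. As in \cite{Gub}, the basic objects are the parallelepipeds spanned by primitive edge vectors at the corners of $P$. Instead of moving them into the interior, we average them. Section \ref{averages} shows that the lattice translates of a Minkowski average of lattice parallelepipeds still cover the space. Consequently, each face of $P$ gives a \emph{convex} set of points of $P+Q$ which decompose in the desired way. In Section \ref{faces} a degree argument shows that these sets cover $P+Q$, provided they meet along every chain of faces, and this can be checked at a single vertex. There is no induction on dimension. When the edge lengths drop to $d-1$ the corner parallelepipeds may stick out of $P$. Section \ref{divisibility} finds substitutes for them next to any edge whose length is not divisible by $d-1$, and the faces without such edges are handled by (\ref{multiples}).

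\subsection{Notation and conventions}
Faces are nonempty, and $P$ is a face of itself. For a face $F$, the linear space parallel to its affine hull $\aff(F)$ is denoted by $\lin(F)$. Moving a vertex to $0$ and passing to the lattice of integer points in $\lin(P)$, we always assume that our $d$-polytopes lie in $\RR^d$.

The \emph{edge vectors} at a vertex $v$ are the primitive integer vectors along the edges leaving $v$. For a linearly independent set $B\subset\ZZ^d$, possibly empty, we put
$$
\Box(B)=\sum_{u\in B}[0,u],\qquad\sigma(B)=\sum_{u\in B}u.
$$
We say that $B$ is \emph{adapted} to a face $F$ if it contains a basis of $\lin(F)$, and that $B$ is a \emph{frame of $P$ at} $v\in\vertex(P)$ if $v+\Box(B)\subset P$. By convexity,
\begin{equation}\label{frame}
|B|\le n\ \text{ and }\ v+nu\in P\ \text{ for all } u\in B\quad\Longrightarrow\quad B\ \text{is a frame at}\ v.
\end{equation}

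\section{Averages of lattice parallelepipeds}\label{averages}

\begin{lemma}\label{average}
Let $B_1,\ldots,B_s\subset\ZZ^d$ be bases of the same linear subspace $V\subset\RR^d$, and let $\theta_1,\ldots,\theta_s\ge0$ be real numbers with sum $1$. Then the zonotope
$$
Z=\theta_1\Box(B_1)+\cdots+\theta_s\Box(B_s)
$$
meets $x+(V\cap\ZZ^d)$ for every $x\in V$.
\end{lemma}

\begin{proof}
We can assume $V\neq0$ and identify $V\cap\ZZ^d\subset V$ with $\ZZ^r\subset\RR^r$. List the elements of all the bases, with repetitions, as column vectors $u_1,\ldots,u_n$. Let $I_j$ be the set of indices coming from $B_j$, and put $a_i=\theta_j$ for $i\in I_j$. Since $x$ is arbitrary, we may translate $Z$ so that its center is $0$. Thus we need a point of $x+\ZZ^r$ of the form $\sum_i\xi_iu_i$ with $|\xi_i|\le a_i/2$.

For $t\in\RR^n$ consider the positive definite matrix, scalar product, and numbers
$$
A(t)=\sum_{i=1}^ne^{t_i}u_iu_i^{\top},\qquad\langle p,q\rangle_t=p^{\top}A(t)^{-1}q,\qquad b_i(t)=e^{t_i}\langle u_i,u_i\rangle_t.
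$$
Let $w$ be a shortest vector in $x+\ZZ^r$ for this scalar product. Comparing it with $w\pm u_i$ we get $|\langle u_i,w\rangle_t|\le\frac12\langle u_i,u_i\rangle_t$. Hence
\begin{equation}\label{voronoi}
w=A(t)A(t)^{-1}w=\sum_{i=1}^n\xi_iu_i,\qquad\xi_i=e^{t_i}\langle u_i,w\rangle_t,\qquad|\xi_i|\le\frac{b_i(t)}2.
\end{equation}

Next we make all $b_i(t)$ close to $a_i$. The smooth function
$$
f(t)=\log\det A(t)-\sum_{i=1}^na_it_i
$$
has the partial derivatives $b_i(t)-a_i$. For every $j$, dropping positive semidefinite summands gives
$$
\det A(t)\ge\det\Big(\sum_{i\in I_j}e^{t_i}u_iu_i^{\top}\Big)=\det(B_j)^2\prod_{i\in I_j}e^{t_i}\ge\prod_{i\in I_j}e^{t_i}.
$$
Taking logarithms and averaging with the weights $\theta_j$ we obtain $f\ge0$. So, for $\varepsilon>0$, the function $f(t)+\varepsilon\|t\|^2$ attains its minimum at a point $t^\varepsilon$, and $\varepsilon\|t^\varepsilon\|^2\le f(0)$. Therefore
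$$
\|\nabla f(t^\varepsilon)\|=2\varepsilon\|t^\varepsilon\|\le2\sqrt{\varepsilon f(0)},
$$
and $b_i(t^\varepsilon)\to a_i$ as $\varepsilon\to0$.

Apply (\ref{voronoi}) with $t=t^\varepsilon$. The coefficients $\xi_i$ stay bounded, so they converge along some sequence $\varepsilon\to0$. As $x+\ZZ^r$ is closed, the limit is the desired point.
\end{proof}

\begin{remark}
The scalar product above approximates the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}, and minimizing $f$ is the standard way to reach that position. Forms of type $A(t)^{-1}$ are also used to realize space tiling zonotopes as Voronoi cells; see \cite{DG}. For $n$ vectors of $\ZZ^r$ in linearly general position, the uniform average over all bases shows that the zonotope they generate has covering radius $\le r/n$. That case is the subject of a conjecture of Henze and Malikiosis \cite[Conj.~1.7]{HM} and of recent work of Alon, Buci\'c, and Davies \cite[Thm.~4]{ABD}. We need arbitrary configurations and weights.
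\end{remark}

\section{Covers indexed by faces}\label{faces}

The next lemma is a variation on the Knaster--Kuratowski--Mazurkiewicz theorem \cite{KKM}, proved by the usual degree argument.

\begin{lemma}\label{chains}
Let $R\subset\RR^d$ be a $d$-polytope, $d\ge1$, and let a convex set $T(F)\subset\RR^d$ be given for every face $F$ of $R$. Assume that
$$
F_s\cap T(F_1)\cap\cdots\cap T(F_s)\neq\emptyset
$$
for every chain of faces $F_1\subsetneq\cdots\subsetneq F_s$, $s\ge1$. Then the sets $T(F)$ cover $R$.
\end{lemma}

\begin{proof}
For every chain $\gamma$ pick a point $z_\gamma$ in the corresponding intersection. The vertices $p_\gamma$ of the second barycentric subdivision of $R$ are indexed by the chains, with $p_\gamma$ in the relative interior of the largest member of $\gamma$. Its simplices correspond to the nested families $\gamma_0\subset\cdots\subset\gamma_q$. Let $\varphi:R\to R$ be affine on these simplices, with $\varphi(p_\gamma)=z_\gamma$.

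The simplex of $\gamma_0\subset\cdots\subset\gamma_q$ is mapped into $T(F)$ for any $F\in\gamma_0$, because $T(F)$ is convex and contains all $z_{\gamma_i}$. So it suffices to show that $\varphi$ is surjective.

We have $\varphi(F)\subset F$ for every face $F$. Hence $\varphi$ maps $\partial R$ to itself, and the linear homotopy from this map to the identity stays in $\partial R$. If $\varphi$ missed an interior point of $R$, then composing with the radial projection from that point would give a map $R\to\partial R$ whose restriction to $\partial R$ is homotopic to the identity. This is impossible since a sphere is not contractible. So the compact set $\varphi(R)$ contains the interior of $R$, and thus equals $R$.
\end{proof}

Now let $P,Q\subset\RR^d$ be rational $d$-polytopes with the same normal fan. Denote by $F\mapsto F'$ the resulting bijection from the faces of $P$ to those of $Q$. Corresponding vertices $v$ and $v'$ have the same edge vectors, and $F\mapsto F+F'$ is an isomorphism onto the face poset of $P+Q$.

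\begin{definition}\label{S}
For a face $F$ of $P$, let $S(F)$ be the convex hull of all points
$$
v+v'+\sigma(B),
$$
where $v\in\vertex(F)$ and $B$ is adapted to $F$, is a frame of $P$ at $v$, and is a frame of $Q$ at $v'$.
\end{definition}

\begin{lemma}\label{decomposable}
$S(F)\subset G(P)+Q$.
\end{lemma}

\begin{proof}
Let $z=\sum_j\theta_jz_j$ be a convex combination of points $z_j=v_j+v_j'+\sigma(B_j)$ as in Definition \ref{S}, and let $D_j\subset B_j$ be a basis of $\lin(F)$. Every $y\in v_j+\Box(D_j)$ satisfies $y\in P$ and $z_j-y\in v_j'+\Box(B_j)\subset Q$. By the convexity of $P$ and $Q$,
$$
Y:=\sum_j\theta_jv_j+\sum_j\theta_j\Box(D_j)\ \subset\ P\cap(z-Q).
$$
Lemma \ref{average}, applied to $V=\lin(F)$ and $x=v_1-\sum_j\theta_jv_j$, yields a point $y\in Y\cap(v_1+\ZZ^d)$. Then $y\in G(P)$ and $z-y\in Q$.
\end{proof}

The edge vectors of a face $F$ at any of its vertices span $\lin(F)$. Extending bases step by step, we get

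\begin{lemma}\label{adapted}
For every chain $F_1\subsetneq\cdots\subsetneq F_s$ of faces of $P$ and every $v\in\vertex(F_1)$ there is a basis of $\lin(F_s)$ which consists of edge vectors at $v$ and is adapted to all $F_i$.\qed
\end{lemma}

Say that $P$ \emph{contains its corner parallelepipeds} if, at every vertex, every linearly independent set of edge vectors is a frame.

\begin{corollary}\label{criterion}
{\rm(a)} If both $P$ and $Q$ contain their corner parallelepipeds then $P+Q=G(P)+Q$.

{\rm(b)} A lattice polytope which contains its corner parallelepipeds is integrally closed.
\end{corollary}

\begin{proof}
(a) Put $T(F+F')=S(F)$. Given a chain $F_1\subsetneq\cdots\subsetneq F_s$, choose $v\in\vertex(F_1)$ and a basis $B$ as in Lemma \ref{adapted}. The point $v+v'+\sigma(B)$ belongs to all $S(F_i)$. It also belongs to $F_s+F_s'$, because $v+\sigma(B)\in P\cap\aff(F_s)=F_s$. Lemmas \ref{chains} and \ref{decomposable} give $P+Q\subset G(P)+Q$, and the opposite inclusion is obvious.

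(b) Let $c\ge2$ be an integer. As $(c-2)v+P\subset(c-1)P$,
\begin{equation}\label{dilate}
\text{a frame of $P$ at $v$ is also a frame of $(c-1)P$ at $(c-1)v$.}
\end{equation}
So (a) applies with $Q=(c-1)P$. It shows that every lattice point of $cP$ is the sum of a lattice point of $P$ and a point of $(c-1)P$, the latter being necessarily a lattice point. Now use induction on $c$.
\end{proof}

\section{Frames along a non-divisible edge}\label{divisibility}

For a vertex $v$ of a lattice polytope let $N_v$ denote the convex hull of $0$ and the edge vectors at $v$. The arithmetic needed for Theorem \ref{lattice} takes place in the plane.

\begin{lemma}\label{polygon}
Let $m\ge2$ be an integer and $\Phi\subset\RR^2$ a lattice polygon with $\E(\Phi)\ge m$ and $0\in\vertex(\Phi)$. Let $u,u'$ be the edge vectors at $0$, and assume that the lattice length $a$ of the edge along $u$ is not divisible by $m$. Then there is a lattice point $w\in\conv(0,u,u')\setminus\RR u$ such that
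$$
{\rm(i)}\ \ (m+1)w\in\Phi\qquad\text{or}\qquad{\rm(ii)}\ \ mw\in\Phi\ \text{ and }\ m(u+w)\in\Phi.
$$
\end{lemma}

\begin{proof}
Note that $a\ge m+1$. If the edge along $u'$ has lattice length $>m$ then $w=u'$ satisfies (i). So assume $mu'$ is a vertex. After a unimodular change of coordinates,
$$
u=(1,0),\qquad u'=(g,h),\qquad0\le g<h,\qquad\gcd(g,h)=1,
$$
and $\Phi$ lies in the upper half-plane. If $g\ge1$ then
$$
(1,1)=\frac{h-g}h\,u+\frac1h\,u'\in\conv(0,u,u').
$$

Suppose $g\ge2$. In the expression
$$
(m+1)(1,1)=\frac{h-g}h\cdot(m+1)u+\frac{m+1}{mh}\cdot mu'
$$
the two coefficients are positive and their sum is $(h-g+1+\frac1m)/h\le1$. So $w=(1,1)$ satisfies (i).

From now on $g\in\{0,1\}$. Let $e$ be the edge at $mu'=(mg,mh)$ which does not contain $0$, let $(p,q)$ be its edge vector at $mu'$, and let $l\ge m$ be its lattice length. Since $mg<a$, the first coordinate increases along one of the two edges leaving $mu'$. It does not increase along $-u'$, so $p\ge1$. The other end of $e$ is $(mg+lp,\,mh+lq)$. If $q\le-h$, then $0\le mh+lq\le(m-l)h$ forces $l=m$ and $mh+lq=0$. This end is then the vertex $(a,0)$, and $a=m(g+p)$, contrary to the assumption. Hence $q\ge1-h$, and the slope of $e$ satisfies $q/p\ge1-h$.

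If $g=0$ then $h=1$ and the slope is nonnegative. As $lp\ge m$, the edge $e$ contains a point $(m,y)$ with $y\ge m$. Since $(m,0)\in\Phi$, we get $(m,m)\in\Phi$, and $w=u'$ satisfies (ii).

If $g=1$ then $h\ge2$, and $e$ contains a point $(m+1,y)$ with
$$
y=mh+\frac qp\ge(m-1)h+1\ge2m-1\ge m+1.
$$
Since $(m+1,0)\in\Phi$, the point $w=(1,1)$ satisfies (i).
\end{proof}

\begin{lemma}\label{flag}
Let $d\ge3$, $m=d-1$, and let $P$ be a lattice $d$-polytope with $\E(P)\ge m$. Let $\{v\}\subsetneq F_1\subsetneq\cdots\subsetneq F_d=P$ be a complete flag of faces such that the lattice length of the edge $F_1$ is not divisible by $m$. Then $P$ has a frame $B\subset N_v$ at $v$, adapted to all $F_i$.
\end{lemma}

\begin{proof}
We can assume $v=0$. The edge vector $u_1$ of $F_1$ satisfies $(m+1)u_1\in P$.

Let $2\le i\le d$. The $2$-faces of $F_i$ containing $F_1$ span $\lin(F_i)$, since they correspond to the extremal rays of the pointed cone generated by the image of $F_i$ in $\lin(F_i)/\RR u_1$. So one of them, say $\Phi_i$, satisfies
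$$
\lin(\Phi_i)\cap\lin(F_{i-1})=\RR u_1.
$$
Lemma \ref{polygon}, applied to $\Phi_i$ in the lattice $\lin(\Phi_i)\cap\ZZ^d$, gives a lattice point $u_i\in N_v$ in $\lin(F_i)\setminus\lin(F_{i-1})$ which satisfies (i) or (ii). In both cases $mu_i\in P$. The set $B=\{u_1,\ldots,u_d\}$ is linearly independent and adapted to all $F_i$.

If (i) holds for all $i\ge2$, then $B$ is a frame by (\ref{frame}) with $n=m+1=d$. Otherwise (ii) holds for some index $j$. Then $P$ contains the parallelogram $m\Box(\{u_1,u_j\})$, as well as the $m-1$ segments $[0,mu_i]$, $i\neq1,j$. Being convex, $P$ contains the Minkowski average of these $m$ sets, which is $\Box(B)$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{main}}
By (\ref{frame}), a rational $d$-polytope with edges of lattice lengths $\ge d$ contains its corner parallelepipeds. So (a) follows from Corollary \ref{criterion}(a). For rational $c\ge2$ we have $\E((c-1)P)\ge d$, and (a), applied to the pair $(c-1)P$, $P$, gives (b).

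For the optimality we use the unimodular $d$-simplex $\Delta\subset\RR^{d+1}$ whose vertices are the standard basis vectors. Let $P=l\Delta$ with $l>0$ rational, so that $\E(P)=l$. Let $c\ge2$ be rational, put $s=(c-1)l$, and assume
\begin{equation}\label{bad}
s\ge1,\qquad l+s-\lfloor s\rfloor<d.
\end{equation}
A point $y\in G(s\Delta)$ has at most one non-integral coordinate, whence $\sum_i\lfloor y_i\rfloor=\lfloor s\rfloor$. So $\sum_i\lfloor z_i\rfloor\ge\lfloor s\rfloor$ for all $z\in G(s\Delta)+P$. But the point
$$
z=(\lfloor s\rfloor-1+\tau,\ \tau,\ \ldots,\ \tau),\qquad\tau=\frac{l+s-\lfloor s\rfloor+1}{d+1}<1,
$$
lies in $cP=(s+l)\Delta$ and violates this inequality. Thus $cP\neq G((c-1)P)+P$.

If $k>2$ and $\frac d{k-1}\le l<d$, take $c=1+d/l\in[2,k]$. Then $s=d$ and (\ref{bad}) holds. So $l\Delta$ is not $k$-convex-normal, and $l$ can be arbitrarily close to $d$.\qed

\subsection{Proof of Theorem \ref{lattice}}
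For $d\le2$ the assertion is contained in (\ref{multiples}). Let $d\ge3$ and $m=d-1$. Call a face of $P$ \emph{divisible} if the lattice lengths of all its edges are divisible by $m$. In particular, vertices are divisible. For $v\in\vertex(P)$ put
$$
C_v=\conv\big(P\cap(v+m\ZZ^d)\big)\subset P.
$$
This is a lattice translate of the $m$th multiple of a lattice polytope, so it is integrally closed by (\ref{multiples}). The two ends of a divisible edge have the same $C_v$. Hence so do all vertices of a divisible face $F$, and we denote this polytope by $C_F$. If $P$ is divisible then $P=C_P$ and we are done. Assume it is not.

Fix an integer $c\ge2$. It suffices to show that every lattice point of $cP$ lies in $(P\cap\ZZ^d)+(c-1)P$. Form the sets $S(F)$ for the pair $P$, $Q=(c-1)P$, and assign to the faces of $cP$ the convex sets
$$
T(cF)=\begin{cases}cC_F&\text{if $F$ is divisible,}\\ S(F)&\text{otherwise.}\end{cases}
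$$
The lattice points of $T(cF)$ lie in $(P\cap\ZZ^d)+(c-1)P$: in the first case because $C_F$ is integrally closed, and in the second by Lemma \ref{decomposable}. So it remains to verify the hypothesis of Lemma \ref{chains}.

Since $\E(P)\ge m$, we have $v+mN_v\subset C_v$. A frame $B$ has at most $d\le cm$ elements, and $0\in N_v$. Therefore, for every frame $B\subset N_v$ at $v$,
\begin{equation}\label{inC}
cv+\sigma(B)\in cv+cmN_v\subset cC_v.
\end{equation}
By (\ref{dilate}), this point also lies in $S(F)$ whenever $v\in F$ and $B$ is adapted to $F$.

Consider a chain $F_1\subsetneq\cdots\subsetneq F_s$ of faces of $P$.

\medskip\noindent\emph{Case 1: $F_s\neq P$.} Choose $v\in\vertex(F_1)$ and a basis $B$ as in Lemma \ref{adapted}. Then $B\subset N_v$ and $|B|\le m$, so $B$ is a frame by (\ref{frame}). The point $cv+\sigma(B)$ lies in $cF_s$ and in all $S(F_i)$. By (\ref{inC}) it also lies in $cC_v=cC_{F_i}$ for every divisible $F_i$.

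\medskip\noindent\emph{Case 2: $F_s=P$.} Let $j$ be the smallest index for which $F_j$ is not divisible. Then $F_i$ is divisible precisely for $i<j$. Pick $v_0\in\vertex(F_1)$. The graph of $F_j$ is connected and has a non-divisible edge. So a path of divisible edges of $F_j$, possibly of length zero, leads from $v_0$ to an end $v$ of a non-divisible edge $e\subset F_j$. Although $v$ need not belong to $F_1$, we have
$$
C_v=C_{v_0}=C_{F_i}\qquad\text{for all } i<j.
$$
Refine $\{v\}\subset e\subset F_j\subset\cdots\subset F_s$ (where possibly $e=F_j$) to a complete flag, and let $B\subset N_v$ be the frame provided by Lemma \ref{flag}. The point $cv+\sigma(B)\in cP$ lies in $S(F_i)$ for $i\ge j$ and, by (\ref{inC}), in $cC_{F_i}$ for $i<j$.

\medskip In both cases $cF_s\cap T(cF_1)\cap\cdots\cap T(cF_s)\neq\emptyset$. Hence $P$ is integrally closed.

That $d-2$ is not enough is well known; see, e.~g., \cite[Thm.~2.1]{CHHH}. We recall the example. Let $d\ge3$ and
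$$
P=(d-2)\conv\big(0,\ e_1,\ \ldots,\ e_{d-1},\ e_1+\cdots+e_{d-1}+(d-1)e_d\big),
$$
where $e_1,\ldots,e_d$ is the standard basis. Then $\E(P)=d-2$. A lattice point of the cone $\RR_+P$ with last coordinate $1$ has all coordinates $\ge1$. So its coefficients with respect to the edge vectors at $0$ add up to at least $d-2+\frac1{d-1}$, with equality for $(1,\ldots,1)$. Thus $P$ has no lattice point with last coordinate $1$, and $(1,\ldots,1)\in2P$ is not a sum of lattice points of $P$.\qed

\subsection{Proof of Theorem \ref{smooth}}
In view of Corollary \ref{criterion}(b), the theorem follows from

\begin{lemma}\label{cubes}
A polytope $P$ as in Theorem \ref{smooth} contains its corner parallelepipeds.
\end{lemma}

\begin{proof}
By convexity, it is enough to show that $v+u_1+\cdots+u_n\in P$ for every vertex $v$ and any distinct edge vectors $u_1,\ldots,u_n$ at $v$. We use induction on $n$, simultaneously for all vertices. The cases $n\le1$ are clear.

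Let $n\ge2$, and let $l_j$ be the lattice length of the edge along $u_j$, numbered so that $l_1$ is the smallest. We can assume $v=0$. Since $P$ is simple, every set of edges at $0$ spans a face. Put $w=l_1u_1$. For $j\ge2$, by smoothness, the $2$-face spanned by $u_1,u_j$ has at $w$ the edge vectors $-u_1$ and $u_j+c_ju_1$ for some $c_j\in\ZZ$. So its points $xu_1+yu_j$ satisfy $x\le l_1+c_jy$. For the point $l_ju_j$ this reads $l_1+c_jl_j\ge0$, and $l_j\ge l_1$ gives $c_j\ge-1$.

Let $J=\{j\ge2:c_j=-1\}$, and let $F$ be the face spanned by $u_1$ and the $u_j$, $j\in J$. In this basis the points of $F$ have nonnegative coordinates. The edge vectors of $F$ at $w$ are $-u_1$ and $u_j-u_1$, $j\in J$, so the sum of the coordinates is $\le l_1$ on $F$. On the other hand, $F$ contains $0$, $l_1u_1$, and all $l_1u_j$, $j\in J$. Hence $F$ is the simplex with these vertices. It has dimension $|J|+1$ and edge lengths $l_1$. By the hypothesis, or trivially if $J=\emptyset$, we get $l_1\ge|J|+1$. Therefore
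$$
\lambda:=l_1+c_2+\cdots+c_n\ge l_1-|J|\ge1.
$$
By the induction assumption at $0$ and at $w$, the polytope $P$ contains
$$
p=u_2+\cdots+u_n\qquad\text{and}\qquad w+\sum_{j=2}^n(u_j+c_ju_1)=p+\lambda u_1.
$$
So it contains $p+u_1$.
\end{proof}

By Corollary \ref{criterion}(a) we also obtain $(P+Q)\cap\ZZ^d=(P\cap\ZZ^d)+(Q\cap\ZZ^d)$ for any two polytopes as in Theorem \ref{smooth} with the same normal fan.

\begin{remark}
(a) Let $\cn(d,k)$ be the infimum of the numbers $l$ such that all rational $d$-polytopes with $\E(P)\ge l$ are $k$-convex-normal. It was left open in \cite{Gub} whether $\cn(d,k)$ stays bounded as $k\to\infty$. Theorem \ref{main} says that $\cn(d,k)=d$ for all $k>2$. For $k=2$ and $d\ge2$ we only know
$$
d-\tfrac12\le\cn(d,2)\le d,
$$
the lower bound coming from (\ref{bad}) with $s=l\in(d-1,d-\frac12)$.

(b) The conjecture in \cite[p.~2310]{mfo} has a finer form, in which the bound on the edge lengths of a simple polytope is the maximal height of the Hilbert basis elements of its corner cones. (The height is the sum of the coefficients with respect to the edge vectors.) An example of Cox, Haase, Hibi, and Higashitani \cite[Ex.~2.3]{CHHH} shows that Theorem \ref{lattice} cannot be refined in this way. In suitable coordinates it is the $7$-simplex $P=\conv(3e_1,\ldots,3e_8)$ in the lattice $\ZZ^8+\ZZ g$, $g=(\frac14,\ldots,\frac14)$, for which $\E(P)=3$. The lattice points of the corner cone at $3e_i$ are generated by the $e_j-e_i$ and by $g-2e_i$. These have heights $\le\frac74$ and lie in $P-3e_i$. Still $P$ is not normal: the only lattice points $y$ with $0\le y\le3g$ coordinatewise are $0,g,2g,3g$, none of which is in $P$, whereas $3g\in2P$.

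(c) The hypothesis of Lemma \ref{cubes} is also necessary, because the $l$th multiple of a unimodular $r$-simplex contains its corner parallelepipeds only for $l\ge r$. We do not settle Oda's question in general, but any counterexample must have a face of this form with $l<r$.
\end{remark}

\end{document}
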